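\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\uH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\st}{\mathfrak{s}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\im}{\operatorname{Im}}

\title{\bf Holomorphic factorization and holomorphic operators\\
through link invariants in SLE and conformal loop ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

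\begin{abstract}
Let a link in space cross a plane that carries a conformal loop ensemble CLE$_\kappa$, $4<\kappa<8$, and evaluate the Kauffman bracket of the link together with the loops. We compute the renormalized mean of this bracket for any number of crossing points, in any simply connected domain, with or without a chordal SLE curve. It is a conformal block, namely an analytically continued partition function of multiple SLE. In the infinite-volume limit it is the product of a holomorphic function determined by the upper half of the link and an antiholomorphic function determined by the lower half. As a consequence we construct the holomorphic operator of spin $8/\kappa-1$ from the curves that pass through short segments, find all its correlation functions, and prove their Ward identities and null-vector equations. For $4<\kappa<8$ this answers a question of Doyon, Riva and Cardy.
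\end{abstract}

\section{Introduction}

Two-dimensional Conformal Field Theory (CFT) is solvable because its correlation functions split into holomorphic and antiholomorphic parts \cite{BPZ,DF}. These parts, the conformal blocks, are multivalued, and their monodromy gives the braid group representations behind the Jones polynomial \cite{TK,Witten}. Schramm--Loewner Evolution (SLE) \cite{Schramm} and the conformal loop ensembles (CLE) \cite{Sheffield} describe the same critical systems rigorously, by random curves, but in that description the splitting is hard to see. When all points lie on the boundary, the blocks are the partition functions of multiple SLE \cite{BBK,KP,FLPW}. For bulk points, probabilities are real and single-valued, and are expected to contain the blocks only through sums that mix the two chiralities. One would like to know which observable of the curves is a single block.

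Doyon, Riva and Cardy \cite{DRC} proposed to look at the probability that SLE$_\kappa$ passes between the ends of a short segment. They argued that its Fourier mode of spin $s$ in the angle of the segment is, to leading order, holomorphic in the position of the segment when
\begin{equation}\label{spin}
\kappa=\frac{8}{s+1}.
\end{equation}
For $s=2$ they identified this mode with the stress-energy tensor, by deriving the Ward identities under smoothness assumptions. They asked for the holomorphic operators of the other spins, such as the fermion expected at $\kappa=16/3$, and for the functional relations between their correlation functions. Lattice versions of these operators were found in \cite{RC,Smirnov}, and were related to quantum groups and braided categories in \cite{BF,IWWZ,Fendley}. A one-point parafermionic observable of SLE was constructed in \cite{Werness}.

Much is now known about correlation functions of CLE in which both chiralities are summed. There are exact formulas for three points on the sphere \cite{ACSW} and for two points in the disc \cite{JSW,CJSW}. Four-point functions on the sphere, null-vector equations for one degenerate insertion, and a realization of minimal models by CLE are announced in \cite{Letter}; see also \cite{Boot}. The closest precedent of our result is at $\kappa=4$, where loops weighted by traces of $SL_2$ monodromies give isomonodromic tau-functions for any number of points \cite{Dubedat,BC}.

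Here we obtain the blocks themselves, for any number of bulk points and every $\kappa\in(4,8)$. We thread a vertical strand through each marked point and regard the strands and the random curves as one tangle in three dimensions. Our main result is that the mean of this tangle, modulo Kauffman's skein relations, is the vector of multiple SLE partition functions, continued to the marked points and their mirror images. Holomorphic factorization and the operators (\ref{spin}) follow by letting points collide. The idea of representing a correlator by a link in a thickened surface comes from topological field theory \cite{Witten,FFFS}. The proof explores the ensemble until the points are separated, a martingale strategy recently advocated in \cite{MW}. Its main difficulty is that the braid group does not act unitarily, so that we must control how much the exploration braids the points.

Section \ref{results} contains the definitions and the three theorems, and Section \ref{motivation} illustrates them with one marked point. Section \ref{general} proves the main theorem. Section \ref{cft} derives the other two and reads them in the language of CFT, and Section \ref{conclusions} concludes. Three appendices treat the analytic properties of the blocks, the braiding estimate, and the loops around a single point.

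\section{Definitions and main results}\label{results}

Throughout, $4<\kappa<8$ and
\[
h=\frac{6-\kappa}{2\kappa},\qquad s=\frac8\kappa-1,\qquad A=e^{2\pi i/\kappa},\qquad
n=-A^2-A^{-2},\qquad n'=-A^4-A^{-4}.
\]
Thus $n=-2\cos(4\pi/\kappa)\in(0,2)$ and $n'=2-n^2=2\cos\pi s$. We write $\CR(z,D)$ for the conformal radius of $D$ at $z$.

Take a ball with $2N$ marked points on its boundary, each carrying a non-zero tangent vector $\nu_j$. Its \emph{skein space} is spanned over $\C$ by the framed tangles that end at the marked points with framings $\nu_j$, modulo isotopy and Kauffman's relations \cite{Kauffman}. These say that a crossing equals $A$ times one smoothing plus $A^{-1}$ times the other, and that a trivial circle equals $n$. A circle around one strand then equals $n'$. The class of a link $\Lambda$ is a number $\langle\Lambda\rangle$, its Jones polynomial up to normalization. Moving the marked points drags the tangles along, so the skein spaces form a flat bundle.

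Our standard ball is the compactified half-space below $\C$. If the marked points $x_1<\dots<x_{2N}$ are real and $\nu_j=i$, the planar link patterns $\alpha$, drawn below the real axis, form a basis. We call \emph{contraction} the joining of two neighbouring ends by an arc. The operator $e_j$ contracts the ends $j,j+1$ and then inserts a new arc between these points. We choose the mirror convention in which transport along a counterclockwise exchange of $x_j,x_{j+1}$, with the framings fixed, is $A^{-1}+Ae_j$.

We use the pure partition functions $Z_\alpha(x)$ of multiple SLE, with the following properties \cite[Theorem 1.10 and Proposition 1.11]{FLPW}. They are positive, smooth, continuous in $\kappa$ and M\"obius covariant with weight $h$, and they solve
\begin{equation}\label{bpz}
\Big[\frac\kappa2\p_j^2+\sum_{i\ne j}\Big(\frac{2}{x_i-x_j}\p_i-\frac{2h}{(x_i-x_j)^2}\Big)\Big]Z_\alpha=0 .
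\end{equation}
We have $Z_\emptyset=1$. As $x_{j+1}-x_j\to0$, the product $(x_{j+1}-x_j)^{2h}Z_\alpha$ tends to $Z_{\alpha\setminus\{j,j+1\}}$ if $\{j,j+1\}\in\alpha$, and to $0$ otherwise. Closing the patterns with another pattern $\beta$ gives a Coulomb gas integral:
\begin{multline}\label{cg}
F_\beta(x):=\sum_\alpha n^{\mathrm{loops}(\alpha,\beta)}Z_\alpha(x)
=\Big(\frac{n\,\Gamma(2-8/\kappa)}{\Gamma(1-4/\kappa)^2}\Big)^{N}\\
\times\int\prod_{i<j}(x_j-x_i)^{2/\kappa}\prod_{p<q}(u_q-u_p)^{8/\kappa}\prod_{p,i}(u_p-x_i)^{-4/\kappa}\,du_1\cdots du_N .
\end{multline}
Here the $u_p$ run along disjoint arcs in $\uH$ that realize $\beta$. The integrand is positive when each $u_p$ is just to the right of the left end of its arc. We call the vector
\[
Z(x)=\prod_j(\nu_j/i)^h\sum_\alpha Z_\alpha(x)\,\alpha
\]
the \emph{block}. Proposition \ref{blocks} will show that it extends to a single-valued holomorphic section of the skein bundle over complex configurations.

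Now let $D\subsetneq\C$ be simply connected, with distinct marked points $z_1,\dots,z_k$. We consider two ensembles. In the \emph{vacuum} case, $\Gamma$ is a nested CLE$_\kappa$ in $D$. In the \emph{chordal} case, $\gamma$ is an SLE$_\kappa$ between two prime ends $x,y$, and $\Gamma$ consists of independent nested CLE$_\kappa$'s in the components of $D\setminus\gamma$. A loop surrounds a point if it winds around it. For $r>0$, let $\Gamma_r$ consist of
\begin{itemize}
\item the loops that surround at least two marked points;
\item the loops that surround only one, $z_j$, and whose complementary component containing $z_j$ has conformal radius at least $r$ there.
\end{itemize}
Draw $\gamma$ and $\Gamma_r$ in the middle plane of the cylinder $D\times[-1,1]$, with vertical framing. Add the strands $\{z_j\}\times[-1,1]$, each with a constant framing whose direction is immaterial. The curves may touch but do not cross, so they can be perturbed in $D\setminus\{z_j\}$ into disjoint simple curves, uniquely up to isotopy. Our observable is the skein class
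\[
X_r=n^{-|\Gamma_r|}\,[\,\text{strands}\cup\gamma\cup\Gamma_r\,],
\]
with $\gamma$ omitted in the vacuum case.

To compare it with the block, take a conformal map $\phi:D\to\uH$. Send $(z,t)$ to the point obtained by rotating $\phi(z)$ downwards about the real axis by the angle $\pi(1-t)/2$. This identifies the cylinder with the standard ball; the upper and lower faces become the upper and lower half-planes. With framings of unit length, put
\begin{equation}\label{ZD}
Z_D=|\phi(y)-\phi(x)|^{2h}\prod_j|\phi'(z_j)|^{2h}\;
Z\big(\phi(x),\phi(y),\phi(z_1),\overline{\phi(z_1)},\dots,\phi(z_k),\overline{\phi(z_k)}\big),
\end{equation}
omitting $x,y$ and the first factor in the vacuum case. By M\"obius invariance this does not depend on $\phi$. Finally let
\[
C_\kappa=\frac{\kappa(8-\kappa)(n-n')}{8\pi(6-\kappa)\sin\pi s}>0,\qquad C_6=1 .
\]

\begin{theorem}\label{main}
For every $\kappa\in(4,8)$, every $D$ and every $z_1,\dots,z_k$, in both the vacuum and the chordal case, $X_r$ is integrable and
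\[
\lim_{r\to0}\,(C_\kappa r^{2h})^{-k}\;\E\,X_r=Z_D .
\]
\end{theorem}

Closing the tangle by any fixed tangle outside the cylinder turns $X_r$ into the bracket of a random link. It turns $Z_D$ into a finite combination of the integrals (\ref{cg}), analytically continued.

In particular, let a framed link $\Lambda$ cross the plane vertically at $z_1,\dots,z_{2N}$, and let $\Lambda_\pm$ be its upper and lower halves. Gluing $\Lambda_+$ to the block gives a number $F_{\Lambda_+}(z)=\langle\Lambda_+\cup Z(z)\rangle$. It is holomorphic in $z$ when $\Lambda_+$ is dragged along with the points. Let $\Lambda_-^*$ be the mirror image of $\Lambda_-$ in the plane.

\begin{theorem}[Holomorphic factorization]\label{factor}
In the vacuum case,
\[
\lim_{D\uparrow\C}\;\lim_{r\to0}\,(C_\kappa r^{2h})^{-2N}\;
\E\big[n^{-|\Gamma_r|}\langle\Lambda\cup\Gamma_r\rangle\big]
=F_{\Lambda_+}(z)\;\overline{F_{\Lambda_-^*}(z)} .
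\]
\end{theorem}

For the holomorphic operators take $D=\uH$, with $x=0$ and $y=\infty$ in the chordal case. Mark the $2k$ ends $w_j\pm\frac12\ep_je^{i\theta_j}$ of $k$ short segments, with framings perpendicular to the segments. On the lower face, contract the two ends of each segment. On the upper face, apply to them the projector $P_j=1-e_j/n$. Each pair of strands is now a hook. Since $P_j$ kills an arc, a configuration contributes only if every hook is caught by a curve that passes between the ends of its segment. Let $\mathcal C(w,\ep,\theta)$ be the resulting limit in Theorem \ref{main}; different $\ep,\theta$ are compared by flat transport. We write
\[
\cL_{-m}(w)=\sum_i\Big(\frac{(m-1)h_i}{(x_i-w)^m}-\frac{\p_i}{(x_i-w)^{m-1}}\Big),
\]
where the sum is over the finite insertion points $x_i\neq w$. The weight is $h_i=s$ at the points $w_j$, and $h_i=h$ at the starting point of $\gamma$.

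\begin{theorem}[Holomorphic operators]\label{holo}
The limit of the spin-$s$ Fourier modes
\begin{equation}\label{psi}
\Psi(w_1,\dots,w_k)=\lim_{\ep\to0}\;\prod_j\Big(\frac{\ep_j^{\,4h-s}}{2\pi n}\int_0^{2\pi}d\theta_j\,e^{-is\theta_j}\Big)\;\mathcal C(w,\ep,\theta)
\end{equation}
exists, is holomorphic in $w_1,\dots,w_k$, and equals
\begin{equation}\label{fused}
\lim_{\delta\to0}\;\prod_j\delta_j^{-2/\kappa}P_j\;Z\big(0,\infty,w_1\mp\tfrac12\delta_1,\dots,w_k\mp\tfrac12\delta_k\big),
\end{equation}
with $0,\infty$ omitted in the vacuum case. In another domain the same limit is $\prod_j\phi'(w_j)^s\,\Psi(\phi(w))$. Moreover:
\begin{enumerate}
\item[(a)] At each $w_j$,
\[
\Big[\p_j^3-\frac{16}{\kappa}\cL_{-2}(w_j)\p_j+\frac{8(8-\kappa)}{\kappa^2}\cL_{-3}(w_j)\Big]\Psi=0 .
\]
\item[(b)] As $w_2\to w_1$, the product $(w_2-w_1)^{2s}\Psi$ tends to $K\,\Psi(w_3,\dots,w_k)$ with a projected double arc inserted between $w_1$ and $w_2$, where
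\[
K=\frac{\Gamma(4/\kappa)\,\Gamma(12/\kappa-1)}{\Gamma(8/\kappa)\,\Gamma(8/\kappa-1)} .
\]
\item[(c)] Add a segment at $u$, contract it on both faces, and apply to it $\frac{3\kappa-8}{4\pi n^2}\lim_{\ep\to0}\ep^{4h-2}\int_0^{2\pi}d\theta\,e^{-2i\theta}$. Then (\ref{psi}) becomes $\cL_{-2}(u)\Psi$. In the chordal case this is the Ward identity
\[
\Big[\sum_j\Big(\Big(\frac1{u-w_j}-\frac1u\Big)\p_j+\frac{s}{(u-w_j)^2}\Big)+\frac h{u^2}\Big]\Psi .
\]
\end{enumerate}
\end{theorem}

\begin{rema}\label{range}
The proof needs $2h$ to be smaller than the exponent $1-\kappa/8$ for a curve to come close to a point. The difference is $(\kappa-4)(12-\kappa)/(8\kappa)$, so the method stops at $\kappa=4$, and we claim nothing for $\kappa\le4$. Also, $\mathcal C$ is not the bare passage probability of \cite{DRC}. It includes the loops, with topological weights.
\end{rema}

\section{Motivations from SLE}\label{motivation}

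This section explains why the bracket and the weight $h$ belong together. The proofs do not depend on it.

Consider first the vacuum case with one point. Each loop around the strand contributes $n'/n$. The law of the conformal radii of the nested loops \cite{SSW} shows that a weight $2\cos\pi\sigma$ per loop, with $0<\sigma<1$, produces a field of scaling dimension $\frac\kappa8[\sigma^2-(1-4/\kappa)^2]$. The bracket chooses $\sigma=s$, and this dimension is then exactly $2h$. So the strand creates a field whose two weights equal the weight of the end of an SLE curve.

Next add a curve from $0$ to $\infty$ in $\uH$. The skein space now has dimension two, with a basis given by a curve passing to the left of $z$ and a curve passing to the right. After averaging over the loops, the two coefficients are
\[
\E\big[\CR(z,\uH\setminus\gamma)^{-2h};\ \gamma\text{ passes left, resp.\ right, of }z\big]=(2\im z)^{-2h}\varphi_\pm(\arg z),
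\]
and It\^o's formula gives
\[
\frac\kappa2\varphi''+(\kappa-4)\cot\vartheta\;\varphi'+8h\,\varphi=0 .
\]
This is equation (\ref{bpz}) for the four points $0,\infty,z,\bar z$. At $\kappa=6$ it says that Schramm's left-passage formula is a continuation of Cardy's crossing formula, a relation studied in \cite{KSS}. With more points there are infinitely many isotopy classes of curves but only finitely many blocks. The skein relations provide the reduction from the former to the latter.

\section{The general result from the exploration of CLE}\label{general}

\subsection{States and blocks}

A \emph{state} $\st$ is a simply connected domain with some marked interior points, and with either no marked boundary points (a vacuum state) or two (a chordal state). It has an ensemble of curves, a skein space $\Sk(\st)$ and a block $Z(\st)$ given by (\ref{ZD}). The normalized block $\hat Z(\st)=\prod_j\CR(z_j)^{2h}Z(\st)$ is conformally invariant.

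A state is \emph{terminal} if it is a vacuum state with one point or a chordal state with none. Then $\hat Z$ is just the strand or the arc. Passing to a subdomain increases hyperbolic distances. We may therefore fix $d_0>0$ and assume that, in all our states, the interior points are at mutual hyperbolic distance at least $d_0$. Constants depend only on $\kappa$, $k$ and $d_0$.

We need a norm on the skein spaces. For each of the finitely many kinds of states, cover the moduli space by finitely many contractible semialgebraic open sets. Over each set, identify the states continuously with a standard one. This gives a flat frame of link patterns. Let $\|\cdot\|$ be the largest modulus of a coordinate in the frames available at a given state.

A semialgebraic set has finitely many components. Hence any other flat frame over such a set is related to ours by finitely many matrices. For the same reason, each of the following \emph{elementary operations} is given in our frames by one of finitely many tangle diagrams:
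\begin{itemize}
\item transport along a path that stays in a fixed contractible semialgebraic set of configurations;
\item contraction of the two boundary points along a boundary arc;
\item insertion of a vacuum state in a half-disc that contains no other marked point.
\end{itemize}
A composition of $\ell$ elementary operations therefore has norm at most $C^\ell$. This bound only counts crossings and components of a diagram, so it remains valid if closed components are erased.

The following properties of the block are proved in Appendix \ref{appblocks}.

\begin{propo}\label{blocks}
\begin{enumerate}
\item[(i)] $Z$ extends to a single-valued holomorphic section of the skein bundle over configurations of distinct framed points of the sphere. It solves (\ref{bpz}) in flat frames and is invariant under M\"obius maps. Complex conjugation of the framed points takes it to its mirror image, with conjugated coefficients.
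\item[(ii)] If two of the points are $w\mp\delta/2$, then near $\delta=0$
\begin{equation}\label{frob}
Z=\delta^{-2h}a+\delta^{2/\kappa}b,\qquad ea=na,\quad eb=0,
\end{equation}
where $a,b$ are holomorphic and even in $\delta$. At $\delta=0$, $a$ is the block of the other points with an arc inserted. The expansion holds jointly for several pairs.
\item[(iii)] If an even set $S$ of the points, with their framings, is shrunk by $z\mapsto\xi+\delta z$, then $Z\to Z(x_S)\otimes Z(x_{S^c})$ locally uniformly as $\delta\to0$. Here the first factor is inserted beneath a small disc around $\xi$. This limit commutes with taking coefficients in (ii) for pairs in $S$ or in $S^c$.
\item[(iv)] $\|\hat Z(\st)\|\le C$ for all states. Suppose that in a sequence of chordal states $\st$ a set $J$ of interior points is separated from all other marked points by half-annuli whose modulus tends to infinity. Suppose that the vacuum state $\st_1$ formed by $J$ and the chordal state $\st_2$ formed by the other points converge. Then $\|\hat Z(\st)-\hat Z(\st_1)\otimes\hat Z(\st_2)\|\to0$, where $\otimes$ denotes insertion.
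\end{enumerate}
\end{propo}

\subsection{Reduction to a single step}

We explore the curves in \emph{steps}. A step starts from a non-terminal state $\st$ and reveals part of its curves. It leaves one or two new states $\st_i$, which share out the interior points of $\st$, and other regions in which all curves are topologically trivial. Given the step, the new states carry independent copies of their ensembles.

Adding the revealed curves to tangles in the new states defines a multilinear \emph{gluing map} $\cG$ with values in $\Sk(\st)$. It includes a factor $1/n$ for each loop that the step has begun. Write $\CR_j$ and $\CR_j'$ for the conformal radius at $z_j$ before and after the step, and $h_+=\max(h,0)$.

\begin{propo}\label{step}
The steps can be chosen so that:
\begin{enumerate}
\item[(a)] $Z(\st)=\E\,\cG\big(\bigotimes_iZ(\st_i)\big)$.
\item[(b)] $\cG$ is, up to the factor $1/n$, a composition of $\ell\geq1$ elementary operations. For some $p>1$ and every $B\geq1$, the variable
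\[
Y=B^\ell\prod_j(\CR_j/\CR_j')^{2h_+}
\]
satisfies $\E\,Y^p\le C(B)$, uniformly in $\st$.
\item[(c)] If steps are applied until all states are terminal, their total number $T$ has all exponential moments.
\end{enumerate}
\end{propo}

We first deduce the main theorem from this proposition.

\begin{proof}[Proof of Theorem \ref{main}]
Apply steps to the non-terminal states, one at a time. Let $M_m$ be the result of applying the first $m$ gluing maps to the blocks of the states then present, so that $M_0=Z_D$. Let $Y_m\ge1$ be the variable in (b) for the $m$-th step, with $B$ large, and put $Y_m=1$ for $m>T$. By Proposition \ref{blocks}(iv),
\[
\|M_m\|\le C\,Y_*\prod_j\CR(z_j,D)^{-2h},\qquad Y_*=\prod_{m\le T}Y_m .
\]
By H\"older's inequality, (b) and (c),
\[
\E\,Y_*\le\sum_m C(B)^{m/p}\,\Pb(T=m)^{1-1/p}<\infty .
\]
So by (a), $M_m$ is a uniformly integrable martingale. At the end each $z_j$ is alone in a vacuum state, of conformal radius $R_j$. Hence
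\begin{equation}\label{terminal}
Z_D=\E\Big[\,t\prod_jR_j^{-2h}\Big],
\end{equation}
where $t$ is the class of the strands and the revealed curves, with a factor $1/n$ per loop. Loops that surround no marked point contribute $n/n=1$ to $t$.

Every loop of $\Gamma_r$ that has not been revealed lies in one of the terminal domains and contributes $n'/n$. Thus
\[
\E[X_r\mid\text{exploration}]=t_r\prod_jf\big(\log(R_j/r)\big).
\]
Here $t_r$ is obtained from $t$ by erasing the loops that are not in $\Gamma_r$, with their factors $1/n$. In particular $t_r=t$ when $r\le\min_jR_j$. The function $f(x)$ is the mean of $(n'/n)^{N(x)}$, where $N(x)$ counts the loops around $0$ of a CLE in the unit disc with conformal radius at least $e^{-x}$. It equals $1$ for $x<0$, and Appendix \ref{apploops} shows that
\begin{equation}\label{fasym}
f(x)=C_\kappa e^{-2hx}(1+o(1)),\qquad x\to\infty .
\end{equation}
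It follows that, for $r\le\CR(z_j,D)$,
\[
r^{-2h}\big|f(\log(R_j/r))\big|\le C\,\CR(z_j,D)^{-2h}\big(\CR(z_j,D)/R_j\big)^{2h_+}.
\]
The bound on the gluing maps also applies to $t_r$. So $r^{-2hk}\E[X_r\mid\text{exploration}]$ is dominated by a multiple of $Y_*$. The same bound with $|n'|$ in place of $n'$, for fixed $r$, shows that $X_r$ is integrable. Dominated convergence, (\ref{fasym}) and (\ref{terminal}) give the theorem.
\end{proof}

The rest of the section proves Proposition \ref{step}. We twice use the following lemma.

\begin{lemma}\label{trials}
Consider trials performed at increasing stopping times, and a non-increasing adapted process $G$ with values in $[0,G_0]$. Suppose that for every $q>0$ there is $\Delta>0$ with this property: at each trial, the conditional probability that there is a next trial, and that $G$ decreases by less than $\Delta$ before it, is at most $q$. Then the number of trials has all exponential moments, with bounds depending only on $G_0$ and on the function $q\mapsto\Delta$.
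\end{lemma}

\begin{proof}
At most $G_0/\Delta$ trials are followed by a decrease of $\Delta$ or more. So the probability of more than $m$ trials is at most $2^mq^{m-G_0/\Delta}$, and $q$ is arbitrary.
\end{proof}

The process $G$ will be built from the Green's functions $G_{ij}$ between marked points, which are bounded in terms of $d_0$. For a Loewner chain $g_t$ in $\uH$ with driving function $W_t$, put $\xi_j=g_t(z_j)-W_t$. Differentiating $G_{ij}=\log|(\xi_i-\bar\xi_j)/(\xi_i-\xi_j)|$ gives Hadamard's formula
\begin{equation}\label{hadamard}
dG_{ij}=-4\,\frac{\im\xi_i}{|\xi_i|^2}\,\frac{\im\xi_j}{|\xi_j|^2}\,dt .
\end{equation}

\subsection{The chordal step}

Let $\st$ be chordal, uniformized as $\uH$ with $x=0$ and $y=\infty$. Let $K_t$ be the hulls of $\gamma$. Run $\gamma$ until the first time $\tau$ at which it swallows a marked point; $\tau$ is finite because $\kappa>4$ \cite{RS}. The points swallowed at time $\tau$ form a set $J$ that lies in the component $U$ closed at that time. The new states are the vacuum state $\st_1=(U;z_J)$ and the chordal state $\st_2$ in $\uH\setminus K_\tau$, from $\gamma(\tau)$ to $\infty$.

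For $t<\tau$, let $\st(t)$ be the chordal state in $\uH\setminus K_t$. Adding $\gamma[0,t]$ maps $\Sk(\st(t))$ to $\Sk(\st)$. This map is the flat transport back along the path of configurations $(\xi_j)$. In a flat frame, the image of $Z(\st(t))$ is
\[
M_t=\prod_j|g_t'(z_j)|^{2h}\;Z\big(W_t,\infty,g_t(z_1),\overline{g_t(z_1)},\dots\big).
\]
By It\^o's formula and equation (\ref{bpz}) at the point $W_t$, it is a local martingale.

Lemma \ref{braid} in Appendix \ref{appbraid} gives a variable $\ell$, with uniformly bounded exponential moments of all orders, such that for every $t<\tau$ the transport is a composition of at most $\ell$ elementary operations. Hence
\begin{equation}\label{dom}
\sup_{t<\tau}\|M_t\|\le C^{\ell+1}\prod_j\CR_j^{-2h}\,(\CR_j/\CR_j')^{2h_+}.
\end{equation}
To bound the conformal radii we use the multi-point estimate of Rezaei and Zhan \cite[Theorem 1.1]{RZ}. For points at mutual hyperbolic distance at least $d_0$, and $r_j\le\im z_j$, it gives
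\[
\Pb\big(\operatorname{dist}(z_j,\gamma)\le r_j\text{ for all }j\big)\le C\prod_j(r_j/\im z_j)^{1-\kappa/8}.
\]
Apply this to all subsets of the points, and use $\CR_j'\ge\operatorname{dist}(z_j,\gamma\cup\R)$. We obtain $\E\prod_j(\CR_j/\CR_j')^a\le C(a)$ for every $a<1-\kappa/8$. Since $2h_+<1-\kappa/8$, H\"older's inequality gives the moment bound in (b). In particular the right side of (\ref{dom}) is integrable.

It remains to find the limit of $M_t$ as $t\uparrow\tau$. The domains $\uH\setminus K_t$ converge to $U$ in the Carath\'eodory sense, as seen from a point of $J$. Map them to the unit disc, sending that point to $0$. The diameter of $\gamma[t,\tau]$ tends to zero, so by Beurling's estimate the diameter of its image does too. This image starts at the tip, and it separates $J$ from $\infty$ and from the other marked points. So $J$ is separated from all other marked points by half-annuli of diverging modulus. The other points converge to the state $\st_2$, by continuity of $g_t$ and $W_t$. Thus Proposition \ref{blocks}(iv) applies.

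The separating crosscuts can be taken in $U$. So the insertion in that proposition, followed by the transport, is precisely $\cG$. This uses one more elementary operation, which completes (b). The transport stays bounded and the conformal radii converge, so $M_t\to\cG(Z(\st_1)\otimes Z(\st_2))$. Together with (\ref{dom}) this proves (a).

\subsection{The vacuum step}

We use the Markovian description of CLE$_\kappa$ in \cite[Section 4.3 and Theorem 5.4]{Sheffield}, whose hypotheses were proved in \cite{MS}; see also \cite{GMQ}. The ensemble can be explored from any boundary point towards any other by an SLE$_\kappa(\kappa-6)$ curve $\eta$. Each excursion of $\eta$ away from its force point is the beginning of a loop rooted at that point, and evolves as a chordal SLE$_\kappa$ aimed at the root. Given $\eta$ up to a stopping time, each unfinished loop is completed by an independent chordal SLE$_\kappa$ to its root. Given these completions, the complementary components contain independent nested CLE's.

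Let $\st$ be a vacuum state with at least two points, and let $d$ be their largest mutual distance. Uniformize by $\uH$ so that two points at distance $d$ lie on the imaginary axis. The numbers $\log|z_j|$ then have a gap of length at least $d/k$. After scaling, the half-annulus $\{1/L<|z|<L\}$, with $L=e^{d/2k}$, contains no marked point and has marked points on both sides. We call these the inner and outer points.

Explore from $-1$ towards $1$. Fix a large constant $L_1$ and a small constant $\rho_0$, and stop as follows.
\begin{itemize}
\item If $L<L_1$, stop when $\eta$ leaves the disc $B(-1,\rho_0)$.
\item If $L\ge L_1$, stop when $\eta$ leaves $\{L^{-1/2}<|z|<L^{1/2}\}$ or hits the positive axis.
\end{itemize}
If $\eta$ hits the positive axis, it \emph{splits} the inner points from the outer ones. The component that has the force point on its boundary is then a chordal state, and the other is a vacuum state. Otherwise there is one new state, from the tip to the force point; it is a vacuum state if these coincide. In all cases the earlier loops lie in the hull and are trivial. The revealed part of the current loop is homotopic to the boundary arc between the force point and the tip.

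\emph{Proof of (b).} The curve stays at a definite hyperbolic distance from the marked points, so $\CR_j/\CR_j'\le C$. To bound the transport, note that among a fixed finite set of directions there is always one whose normal makes an angle at least $c_k>0$ with every difference $z_i-z_j$. If the arguments of these differences vary by less than $c_k$, the projections of the points on that direction keep their order. This is a convex condition.

If $L<L_1$, the difference quotients of $g_t$ at the marked points are $1+O(\rho_0^2)$, so the previous remark applies to all points at once. If $L\ge L_1$, normalize the uniformizing map to fix $0$ and $\infty$, with derivative $1$ at $0$. Before the split, it extends by reflection to $\{|z|<L^{-1/2}\}$ and $\{|z|>L^{1/2}\}$, univalently and with disjoint images. By Koebe's theorems, the arguments of the differences of inner points vary by $O(L^{-1/2})$. The same holds for the outer points in the coordinate $1/z$. The inner images also remain smaller in modulus than the outer ones.

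In both cases the configuration stays in one of finitely many contractible semialgebraic sets. So $\cG$ consists of a transport, a contraction divided by $n$, and possibly an insertion. In particular $Y$ is bounded.

\emph{Proof of (a).} Now send the target to $\infty$, and let $O_t$ be the image of the force point. Then
\[
dW=\sqrt\kappa\,dB+\frac{\kappa-6}{W-O}\,dt,\qquad dO=\frac{2\,dt}{O-W}.
\]
The integrals converge absolutely, because $|W-O|$ is a multiple of a Bessel process of dimension $3-8/\kappa>1$. In a flat frame put
\[
M_t=\frac1n\,|W_t-O_t|^{2h}\prod_j|g_t'(z_j)|^{2h}\;Z^{\circ}\big(O_t,W_t,g_t(z_1),\overline{g_t(z_1)},\dots\big),
\]
where $Z^\circ$ is the block with $O_t$ and $W_t$ contracted. The contraction kills $b$ in (\ref{frob}). So $M_t$ is a smooth function of its arguments across $W=O$, where it equals the block of the vacuum state. In particular $M_0=Z(\st)$.

For ordinary SLE$_\kappa$, both $g_t'(O)^h\prod_j|g_t'(z_j)|^{2h}Z^\circ$ and $g_t'(O)^h|W-O|^{-2h}$ are local martingales. The second is the local density of SLE$_\kappa(\kappa-6)$. So their ratio has zero drift for our process when $W\ne O$. The times at which $W=O$ have Lebesgue measure zero, and It\^o's formula shows that $M_t$ is a local martingale.

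It is bounded, by (b) and Proposition \ref{blocks}(iv). If there is no split, its final value is $\cG(Z(\st_1))$ by definition. At a split, $\eta$ is a chordal SLE aimed at the force point which swallows the points on the other side. The limit is then $\cG(Z(\st_1)\otimes Z(\st_2))$, exactly as in the chordal step. This proves (a).

\emph{Proof of (c).} Fix a set $J$ of marked points. Regard as trials the vacuum steps applied to states whose set of points is $J$, and take $G=\sum_{i<j\in J}G_{ij}$. There is a next trial only if there is no split.

Almost surely, $\eta$ reaches the positive axis and stays at a positive distance from $0$ and $\infty$. So the probability of no split is at most $q$ once $L\ge L(q)$. If $L\le L(q)$, the two points on the imaginary axis range over a compact set. The step includes the part of $\eta$ before its exit from $B(-1,\rho_0)$, whose half-plane capacity is almost surely positive and has a fixed law. By (\ref{hadamard}), $G$ decreases by at least some $\Delta(q)$ with probability at least $1-q$. Lemma \ref{trials} therefore applies to each $J$.

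Finally, a chordal step either divides its set of points, which happens fewer than $k$ times in all, or leaves them together in a vacuum state. Hence $T$ is at most twice the number of vacuum steps plus $2k$. This completes the proof of Proposition \ref{step}. \qed

\section{CFT interpretation}\label{cft}

Theorem \ref{main} identifies a strand with the degenerate bulk field of weights $(h,h)$. The upper end of the strand carries its holomorphic half and the lower end its antiholomorphic half. The boundary of the domain couples the two halves, and they decouple when it is removed.

\begin{proof}[Proof of Theorem \ref{factor}]
Choose the origin distinct from the $z_j$. Take $\phi:D\to\uH$ with $\phi(0)=i$ and $\phi'(0)=\delta>0$. As $D\uparrow\C$ we have $\delta\to0$, and $(\phi(z)-i)/\delta\to z$ locally uniformly, by Koebe's theorems.

Apply the M\"obius map $\zeta\mapsto\delta/(\zeta+i)$ to the points in (\ref{ZD}). The lower points converge to $1/\bar z_j$, and the upper ones form a cluster of size of order $\delta^2$. By Proposition \ref{blocks}(i) and (iii), $Z_D$ converges to the disjoint union of $Z(z)$, hanging from the upper face, and its mirror image, standing on the lower face. Now glue $\Lambda_+$ and $\Lambda_-$. The bracket is multiplicative under disjoint union, and mirror reflection conjugates it because $|A|=1$.
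\end{proof}

Thus the matrix of mean brackets, indexed by the upper and lower halves of the link, has rank at most one. On average, the critical plane cuts every link into a split link. For a mirror-symmetric link the mean is non-negative, although the individual brackets need not be.

\begin{proof}[Proof of Theorem \ref{holo}]
Apply (\ref{frob}) jointly to the $k$ pairs on the upper face and the $k$ pairs on the lower face. On the upper face $\delta_j=\ep_je^{i\theta_j}$, and the two framings contribute $e^{2ih\theta_j}$. The projector kills $a$ and fixes $b$. Since $2/\kappa+2h=s$, it leaves the factor $\ep_j^{2/\kappa}e^{is\theta_j}$. On the lower face the contraction kills $b$. The phases cancel, and to leading order the pair disappears, leaving the factor $n\ep_j^{-2h}$. Therefore
\[
\mathcal C(w,\ep,\theta)=\prod_j\big(n\,\ep_j^{\,s-4h}e^{is\theta_j}\big)\;\Big(\Psi(w)+O\big(\textstyle\sum_j\ep_j^2\big)\Big),
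\]
with $\Psi$ given by (\ref{fused}). This proves existence and holomorphy. A conformal map multiplies $\ep_je^{i\theta_j}$ by $\phi'(w_j)$ to leading order, and (\ref{ZD}) supplies the factor $|\phi'(w_j)|^{4h}$. This gives the covariance.

For (a) and (c) we use the usual fusion argument \cite{BPZ}. Write $a=a_0+\delta^2a_2+\cdots$ and $b=b_0+\delta^2b_2+\cdots$ in (\ref{frob}), and substitute in equation (\ref{bpz}) at the point $w+\delta/2$. The first orders give
\begin{gather*}
\p_wa_0=0,\qquad (3\kappa-8)\,a_2=2\cL_{-2}a_0,\\
(\kappa+8)\,b_2=\Big(2\cL_{-2}-\frac\kappa8\p_w^2\Big)b_0,\qquad \kappa\,\p_wb_2=\cL_{-3}b_0,
\end{gather*}
where the $\cL_{-m}$ act on the other points, all of weight $h$. Taking the coefficient $b_0$ at another pair replaces that pair in $\cL_{-m}$ by one point of weight $2h+2/\kappa=s$. Taking $a_0$ removes the pair. Eliminating $b_2$, with $\p_w\cL_{-2}=\cL_{-2}\p_w+\cL_{-3}$, gives (a).

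A segment contracted on both faces contributes $n^2\ep^{-4h}$ times a series in $\delta^2$ and $\bar\delta^2$. Its spin-two mode starts with $\delta^2a_2$, which gives (c). The second form of (c) follows by translation invariance.

For four real points, with $\alpha=\{\{1,4\},\{2,3\}\}$, the solution of (\ref{bpz}) is
\[
Z_\alpha=K\,(x_4-x_1)^{-2h}(x_3-x_2)^{-2h}\,\chi^{2/\kappa}\,{}_2F_1\Big(\frac4\kappa,1-\frac4\kappa;\frac8\kappa;\chi\Big),\qquad
\chi=\frac{(x_2-x_1)(x_4-x_3)}{(x_3-x_1)(x_4-x_2)} .
\]
The projectors kill the other pattern. So the vacuum two-point function is $K(w_2-w_1)^{-2s}$ times the projected double arc. Proposition \ref{blocks}(iii) then gives (b).
\end{proof}

The same four-point formula shows that, with one segment and a curve from $0$ to $\infty$, $\Psi$ is $Kw^{-s}$ times a fixed tangle. This is the function predicted in \cite{DRC}.

At $\kappa=16/3$ we can identify the operator completely. Here $s=1/2$, $n=\sqrt2$ and $K=2^{-1/2}$. Inside any closed diagram, two parallel projected double strands may then be replaced by a double cap and a double cup \cite{KL}. Take $k$ even in the vacuum case, and close $\Psi$ by double arcs joining $w_1$ to $w_2$, $w_3$ to $w_4$, and so on. An exchange of two points acts by a scalar, which by (b) is $-1$. So the closure is single-valued and antisymmetric. It has simple poles with residues given by (b), and it vanishes at infinity by covariance. Liouville's theorem and induction give
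\[
2^{-k/4}\operatorname{Pf}\Big(\frac1{w_j-w_i}\Big)_{i,j=1}^k ,
\]
with zeros on the diagonal. The operator is the free fermion.

\section{Conclusions}\label{conclusions}

For $4<\kappa<8$, the conformal blocks of the degenerate field of weight $h$, with any number of bulk points, are mean values of link invariants in CLE$_\kappa$. Their braiding is the effect of dragging the link, and their factorization into chiral halves is a property of the random loops. The operator of spin $8/\kappa-1$ is carried by the curves that pass through a short segment. Its correlation functions are holomorphic and obey the relations that CFT requires.

Two extensions remain open. One is the range $\kappa\le4$, where a curve passing close to a strand is too singular for our estimate and should have to be subtracted. This range contains the integer spins in (\ref{spin}). The other is the extension to surfaces of higher genus, where the skein space of the thickened surface should play the role that it plays here.

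\appendix

\section{Analytic properties of the block}\label{appblocks}

We prove Proposition \ref{blocks}.

\emph{Continuation.} Equations (\ref{bpz}) express each $\p_j^2F$ through derivatives of lower order. So every derivative of a solution $F$ is a combination of the finitely many $\p_IF=\prod_{i\in I}\p_iF$, with coefficients that are homogeneous polynomials in the $1/(x_i-x_j)$. The vector $(\p_IF)$ thus solves a linear first-order system. Hence $F$ is analytic and continues holomorphically along every path of distinct points.

Along a path of length $O(\rho)$ on which all distances are at least $\rho$, the vector $(\rho^{|I|}\p_IF)$ changes by a bounded factor. So if the points of a set $S$ are placed at $\xi+\delta y_i$, then $F$ grows at most like a power of $1/\delta$. The space of solutions is finite-dimensional. The Jordan decomposition of the monodromy in $\delta$ therefore gives a convergent expansion
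\begin{equation}\label{nilsson}
F=\sum_{\mu,m}c_{\mu,m}\,\delta^\mu(\log\delta)^m .
\end{equation}
Here $m$ is bounded, $\mu$ ranges over finitely many sets $\mu_0+\mathbb N$, and the coefficients are holomorphic in the other variables.

\emph{Two colliding points.} For $x_j,x_{j+1}=w\mp\delta/2$, the most singular part of (\ref{bpz}) is $\frac\kappa2\p_\delta^2+\frac2\delta\p_\delta-\frac{2h}{\delta^2}$. Its exponents $-2h$ and $2/\kappa$ differ by $s\notin\mathbb Z$. So (\ref{nilsson}) reads $\delta^{-2h}a+\delta^{2/\kappa}b$, without logarithms. Each term is a solution, and vanishes if its leading coefficient does. The system is symmetric under $\delta\to-\delta$, so $a$ and $b$ are even.

By the asymptotics of $Z_\alpha$, the component $a_\alpha$ vanishes unless $\{j,j+1\}\in\alpha$. Hence $e_ja=na$, and $a$ has the stated value at $\delta=0$.

If $\{j,j+1\}\in\beta$, substitute $u=w+\delta v/2$ for the corresponding variable in (\ref{cg}). This shows that $F_\beta$ is $\delta^{-2h}$ times a holomorphic function. So the contraction of $b$ lies in the kernel of the matrix $(n^{\mathrm{loops}(\alpha,\beta)})$ of the remaining points. This matrix is invertible for all but finitely many $n$, since its diagonal has the highest degree. For those $\kappa$ we get $e_jb=0$.

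Continuation along $\delta\to e^{i\pi}\delta$ multiplies the two terms by $e^{-2\pi ih}=A+A^{-1}n$ and by $A$. Thus, given $e_ja=na$, the relation $e_jb=0$ holds if and only if this continuation acts on $Z$ as $A+A^{-1}e_j$. The latter identity passes to limits in $\kappa$. Indeed, $Z_\alpha$ is continuous in $\kappa$, and pointwise convergence of solutions of the first-order system implies convergence of their derivatives and continuations. So it holds for every $\kappa$.

The operator $A+A^{-1}e_j$ is the inverse of the transport $A^{-1}+Ae_j$. Likewise, a full turn of $\nu_j$ multiplies $Z$ by $e^{2\pi ih}=-A^3$, and its transport is $-A^{-3}$. These loops generate the fundamental group, so $Z$ is single-valued.

The infinitesimal M\"obius identities continue from real configurations, and give M\"obius invariance. The mirror symmetry also only needs to be checked at real configurations. There it reverses all $2N$ framings. Turning each of them by $\pi$ multiplies $Z$ by $(-A^3)^N$ and twists each of the $N$ arcs once, and these factors cancel. This proves (i), and (ii) for one pair.

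\emph{Real clusters.} Let $S$ be a set of consecutive indices, with $x_i=\xi+\delta y_i$ real for $i\in S$. Call a pattern \emph{split} if it links $S$ only to itself, and write it as $(\alpha',\alpha'')$. We claim that, as $\delta\to0$,
\begin{align}
\delta^{|S|h}Z_\alpha&\to
\begin{cases}Z_{\alpha'}(y)\,Z_{\alpha''}(x_{S^c})&\text{if $\alpha$ is split,}\\ 0&\text{otherwise,}\end{cases}
&&|S|\text{ even},\label{even}\\
\delta^{(|S|-1)h}Z_\alpha&=O(1),&&|S|\text{ odd}.\label{odd}
\end{align}

Let $|S|$ be even, and fix a split $\beta$. In (\ref{cg}), rescale the integration variables of $\beta'$ along with the cluster. For any variable outside the cluster, the exponents of its interactions with the cluster add up to zero. Hence
\begin{equation}\label{Flimit}
\delta^{|S|h}F_\beta\to F_{\beta'}(y)\,F_{\beta''}(x_{S^c}).
\end{equation}

We also use the cascade relation \cite{Wu,Zhan,FLPW}. For a link $\{i,j\}\in\alpha$, let $\gamma$ be an SLE$_\kappa$ from $x_i$ to $x_j$. Then $Z_\alpha$ is $|x_j-x_i|^{-2h}$ times the mean of the product of the pure partition functions of the components of $\uH\setminus\gamma$. The product is taken to be zero if $\gamma$ separates two linked points.

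For split $\alpha$, apply this to a link in $S$. The curve is then $\xi+\delta\tilde\gamma$, where $\tilde\gamma$ is a bounded curve whose law does not depend on $\delta$. The bounded components scale exactly. The unbounded one contains a smaller cluster, and its uniformizing map tends to the identity near $x_{S^c}$. By Fatou's lemma and induction on $|S|$, in which we let the outer points converge as well,
\[
\liminf\delta^{|S|h}Z_\alpha\ge Z_{\alpha'}(y)\,Z_{\alpha''}(x_{S^c}).
\]
Multiply these bounds by the positive numbers $n^{\mathrm{loops}(\alpha,\beta)}$ and sum over split $\alpha$. The result is already the whole limit (\ref{Flimit}). Since all $Z_\alpha$ are positive, this proves (\ref{even}).

Let $|S|$ be odd. Choose $\beta$ that links an extreme point $x_e$ of the cluster to its neighbour outside, and links the rest of $S$ to itself. Rescale as before. Near the cluster, the variable $u$ of the outgoing arc contributes at most $C|u-x_e|^{-4/\kappa}$, which is integrable. So $F_\beta=O(\delta^{-(|S|-1)h})$. As $Z_\alpha\le CF_\beta$, this proves (\ref{odd}).

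The monodromy in (\ref{nilsson}) is a full twist. Its eigenvalues on the skein space are powers of $A$ up to sign, so the exponents $\mu$ are real. Statements (\ref{even}) and (\ref{odd}) say that certain coefficients vanish, and identify the leading one. The coefficients are holomorphic, so these statements extend to all complex configurations and all subsets $S$. This proves the limit in (iii).

\emph{Simultaneous degenerations.} Let $\alpha_0$ be a pairing of the points, and put
\[
\hat Z=Z\prod_{\{i,j\}\in\alpha_0}(x_i-x_j)^{2h}.
\]
In a flat frame this is a multivalued function on the moduli space of $2N$ points on the sphere. That space has a smooth compactification whose boundary is a divisor with normal crossings \cite{Knudsen}. There is one component $\mathcal D_S$ for each division $S\,|\,S^c$ into parts of at least two points, and along it the cluster $S$ collapses.

In a chart with boundary coordinates $t_1,\dots,t_q$ the monodromies commute. So $\hat Z$ is a convergent sum of terms $\prod_et_e^{\mu_e}(\log t_e)^{m_e}$, with holomorphic coefficients. The possible pairs $(\mu_e,m_e)$ can be read off at generic points of $\{t_e=0\}$. This gives the joint expansion in (ii) and the last sentence of (iii).

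Suppose that a divisor cuts at most one pair of $\alpha_0$. By (\ref{even}) and (\ref{odd}), $\hat Z$ is bounded near its generic points, so only terms with $\mu_e>0$ or $\mu_e=m_e=0$ occur. If all divisors through a point have this property, then $\hat Z$ extends continuously to closed sectors near that point. On a divisor that cuts no pair, its value is the tensor product of the two smaller normalized blocks, by (iii) and continuity.

For a state, let $\alpha_0$ pair $z_j$ with $\bar z_j$, and $x$ with $y$. Up to a phase, $\hat Z$ is then the normalized block of Section \ref{general}. We claim that states accumulate only on divisors that cut at most one pair. If $\mathcal D_S$ cut the pairs of $z_i$ and $z_j$, then $|z_i-z_j|/|z_i-\bar z_j|$ would tend to $0$ or $\infty$. But this ratio lies between $\tanh(d_0/2)$ and $1$. If it cut the pair of $z_j$ and the pair $\{x,y\}$, then the cross-ratio
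\[
\frac{(z_j-x)(\bar z_j-y)}{(z_j-y)(\bar z_j-x)}
\]
would tend to $0$ or $\infty$. But it has modulus one.

The closure of the set of states is compact, so it is covered by finitely many semialgebraic sectors on which $\hat Z$ is continuous. Hence $\|\hat Z\|$ is bounded. In the second part of (iv), every limit point lies on $\mathcal D_S$ with $S=\{z_j,\bar z_j:j\in J\}$, which cuts no pair. The assertion follows from the value of $\hat Z$ there. \qed

\section{Braiding under the Loewner flow}\label{appbraid}

\begin{lemma}\label{braid}
In the chordal step there is a random variable $\ell$ such that, for every $t<\tau$, the transport over $[0,t]$ is a composition of at most $\ell$ elementary operations. For every $\lambda$, the mean $\E\,e^{\lambda\ell}$ is bounded uniformly in the state.
\end{lemma}

\begin{proof}
Say that two points are \emph{aligned} if $\arg\xi_i=\arg\xi_j$. For a total order $\prec$ of the indices, let $\Omega_\prec$ be the set of configurations in which $|\xi_i|<|\xi_j|$ for every aligned pair with $i\prec j$. These open semialgebraic sets cover the configuration space. Each is contractible, because we can move the numbers $\log|\xi_j|$ linearly to fixed values in the order $\prec$ while keeping the arguments fixed.

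For each pair $i,j$, define stopping times $S_1<T_1<S_2<\cdots$ before $\tau$. Here $S_m$ is the next time at which the pair is aligned, and $T_m$ is the next time at which $|\xi_i|=|\xi_j|$. Let $N_{ij}$ be the number of the $S_m$.

Consider a time interval $[t_1,t_2]$ such that $(t_1,t_2]$ contains no $T_m$ of any pair. A pair that is aligned at some time of the interval keeps the order of its moduli from then until $t_2$. So the path stays in $\Omega_\prec$, where $\prec$ is the order of the moduli at time $t_2$. A short interval around each $T_m$ also lies in a single $\Omega_\prec$. Hence we may take $\ell=2+2\sum N_{ij}$.

We apply Lemma \ref{trials} to the trials $S_m$, with $G=G_{ij}$. By the Markov property, scaling and symmetry, we may start from $z_i=e^{i\vartheta}$ and $z_j=\lambda e^{i\vartheta}$, with $\lambda>1$ and $\vartheta\le\pi/2$. Given $q$, we must find $\Delta$ such that, with probability at least $1-q$, either the moduli stay distinct until $\tau$, or $G_{ij}$ decreases by $\Delta$ before they meet. Recall that $|\xi_j-z_j|\le7R$ while the hull is contained in $B(0,R)$. There are three cases.

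\emph{Case 1: $\lambda>\lambda_1$.} Since $\kappa>4$, the closed unit half-disc is swallowed in finite time \cite{RS}. Choose $R$ so that, with probability at least $1-q$, this happens before the hull leaves $B(0,R)$. Take $\lambda_1=1+14R$. On this event $|\xi_i|<|\xi_j|$ until $\tau$.

\emph{Case 2: $\lambda\le\lambda_1$ and $\vartheta<\vartheta_0$.} The curve almost surely stays at a positive distance from any fixed non-zero real point. By scaling, we can choose $\rho\in(0,1/2)$ so that, with probability at least $1-q$, it avoids $B(1,\rho)$ and $B(\lambda,\rho)$. Take $\vartheta_0$ much smaller than $\rho/\lambda_1$. On this event and for $t<\tau$, the map $g_t-W_t$ extends univalently to both discs. It is positive and increasing on $(1-\rho,\infty)$.

Suppose that $\lambda\le1+\rho/2$. By Koebe's distortion theorem, both $g_t-W_t$ and $g_t'$ have argument $O(\vartheta_0/\rho)$ on the segment $[z_i,z_j]$. So $|g_t-W_t|$ increases along the segment.

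Suppose instead that $\lambda>1+\rho/2$, and put $m=\max(g_t'(1),g_t'(\lambda))$. Koebe's theorems give
\[
g_t(\lambda)-g_t(1)\ge c\rho m,\qquad |g_t(z_i)-g_t(1)|+|g_t(z_j)-g_t(\lambda)|\le C\lambda_1\vartheta_0m .
\]
In both situations $|\xi_i|<|\xi_j|$ until $\tau$.

\emph{Case 3: $\lambda\le\lambda_1$ and $\vartheta\ge\vartheta_0$.} The two points are at hyperbolic distance at least $d_0$, so they range over a compact set on which $\lambda>1$. There is $R>0$ such that, while the hull is contained in $B(0,R)$, the moduli are distinct and $dG_{ij}\le-c\,dt$ by (\ref{hadamard}). With probability at least $1-q$, this lasts for a time at least $t_0(q)>0$. Take $\Delta=ct_0$.

Lemma \ref{trials} now gives uniform exponential moments for each $N_{ij}$. H\"older's inequality gives them for $\ell$.
\end{proof}

\section{Loops around a single point}\label{apploops}

We prove (\ref{fasym}). By \cite{SSW}, the successive decrements of the log conformal radius of the loops around a point are independent copies of a positive variable $B$ with
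\[
\E\,e^{-\lambda B}=\frac{n}{D(\lambda)},\qquad
D(\lambda)=2\cos\Big(\pi\sqrt{(1-4/\kappa)^2-8\lambda/\kappa}\Big),\qquad\lambda\geq0 .
\]
At $\kappa=6$ we have $n=n'$ and $f=1$, so assume $\kappa\neq6$. For large $\operatorname{Re}\lambda$, summing over the number of loops gives
\[
\int_0^\infty e^{-\lambda x}\big(f(x)-1\big)\,dx=\frac{n'-n}{\lambda\,(D(\lambda)-n')} .
\]
The right side is meromorphic. In vertical strips it decays like $e^{-c\sqrt{|\lambda|}}$, so we may shift the contour in the inversion formula to the left.

Since $D(0)=n$, the residue at $\lambda=0$ is $-1$, and it cancels the constant. The other poles are simple and occur where the square root lies in $\pm s+2\mathbb Z$. The rightmost of them is $\lambda=-2h$, and the remaining ones lie to the left of both $0$ and $-2h$. Since $D'(-2h)=8\pi\sin(\pi s)/(\kappa s)$, the residue at $-2h$ is $C_\kappa$. This proves (\ref{fasym}). \qed

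\end{document}
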